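\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Exp}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lip}{Lip}

\title{Absolute continuity of stationary measures for typical semigroup actions of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

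\begin{document}
\maketitle

\begin{abstract}
We consider random compositions of finitely many diffeomorphisms of a closed manifold. We prove that for a typical tuple of at least two maps, and for every choice of probabilities, an ergodic stationary measure is absolutely continuous if the entropy of the probabilities exceeds the mean rate of volume contraction, and singular if it is smaller. No contraction, hyperbolicity or closeness to a conservative system is assumed. On the circle we also find the dimension of the stationary measures, both for systems with an absorbing domain and for minimal ones.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{History}
Kleptsyn, Kudryashov and Okunev~\cite{KKO} proved that a generic iterated function system (IFS) of orientation-preserving circle diffeomorphisms either maps some finite union of arcs strictly into itself or is robustly minimal. Their main tool is the random dynamics obtained by giving positive probabilities to the generators. Their alternative tells where the random orbits go. This paper is about how these orbits are distributed. For a typical IFS on the circle, or on any other closed manifold, we find the threshold between absolutely continuous and singular stationary measures.

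There is one obvious obstruction to absolute continuity. A random composition of length $n$ is essentially one of $e^{Hn}$ maps, where $H$ is the entropy of the probabilities, and it multiplies volume by about $e^{\chi n}$, where $\chi$ is the sum of the Lyapunov exponents. If $H+\chi<0$, the images cannot fill a set of positive volume. One expects that typically nothing else goes wrong.

This expectation has been confirmed for many families of contractions of the line. The model result is Solomyak's theorem on Bernoulli convolutions~\cite{So}, obtained by the transversality method of Pollicott and Simon~\cite{PS}. Nonlinear and projective families were treated in~\cite{SSU,BPS}, and Hochman~\cite{Ho} and Shmerkin~\cite{Sh} went beyond transversality for similarities. Tsujii~\cite{Ts1,Ts2} proved absolute continuity for generic area-expanding skew products and partially hyperbolic surface endomorphisms. For affine contractions in any dimension, Jordan, Pollicott and Simon~\cite{JPS} found the threshold in a model where every word of the semigroup receives its own independent error.

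A minimal IFS on the circle contracts only locally and along almost every sequence, see~\cite{Ma}, and much less is known about it. Dimensions of stationary measures were studied by Hochman and Solomyak~\cite{HS} for projective maps and by He, Jiao and Xu~\cite{HJX} for circle diffeomorphisms. Absolutely continuous projective examples were constructed by Bourgain~\cite{Bo} and Kittle~\cite{Kit}. In higher dimension there may be no contraction at all. Ledrappier and Young~\cite{LY} computed the dimension of sample measures under a diffuse noise. For finitely many maps, the recent results of Brown, Lee, Obata and Ruan~\cite{BLOR}, DeWitt and Dolgopyat~\cite{DD}, B\'enard and Zhang~\cite{BZ}, and Brown, Eskin, Filip and Rodriguez Hertz~\cite{BEFR} concern conservative or nearly conservative systems, or invariant measures, under expansion hypotheses on the derivative.

\subsection{Main results}
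Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$, and let $s\ge2$. By an IFS we mean a tuple $F=(f_1,\dots,f_s)$ of $C^2$ diffeomorphisms of $M$. Probability vectors $p=(p_1,\dots,p_s)$ always have positive entries. A probability measure $\mu$ is \emph{stationary} if $\mu=\sum p_i(f_i)_*\mu$, and \emph{ergodic} if it is an extreme point of the set of stationary measures. Put
\[
 H=-\sum_i p_i\log p_i,\qquad \chi=\chi(\mu)=\sum_i p_i\int\log|\det Df_i|\,d\mu .
\]
Our notion of a typical system is a version of prevalence~\cite{HSY}.

\begin{definition}\label{d:typical}
A property holds for a \emph{typical} IFS if every neighborhood of the identity in $\Diff^\infty(M)^s$ carries a compactly supported probability measure $\bbP$ such that, for \emph{every} IFS $(f_1^0,\dots,f_s^0)$ and $\bbP$-almost every $(h_1,\dots,h_s)$, the property holds for $(h_1\circ f_1^0,\dots,h_s\circ f_s^0)$.
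\end{definition}

In particular, such a property is dense in $\Diff^r(M)^s$ for each $r=2,\dots,\infty$. The perturbation is chosen once, and the same $s$ maps are then used at all times. The main result is the following.

\begin{theorem}\label{t:ac}
For a typical IFS, for every probability vector $p$ and every ergodic stationary measure $\mu$,
\begin{itemize}
\item if $H+\chi(\mu)>0$, then $\mu$ is absolutely continuous;
\item if $H+\chi(\mu)<0$, then $\mu$ is singular.
\end{itemize}
\end{theorem}

The second assertion is elementary and holds for every IFS. To our knowledge, the first one is new already on the circle. On the way to it we prove a dimension estimate. Put
\[
 \alpha(\mu)=d\quad\text{if } H+\chi\ge0,\qquad \alpha(\mu)=dH/|\chi|\quad\text{if } H+\chi<0 .
\]

\begin{theorem}\label{t:dim}
For a typical IFS and every $p$, an ergodic stationary measure $\mu$ gives zero mass to all Borel sets of Hausdorff dimension less than $\alpha(\mu)$. If $M$ is the circle, $\mu$ is carried by a set of dimension $\alpha(\mu)$.
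\end{theorem}

Theorem~\ref{t:ac} also gives information about minimal sets, which involve no probabilities. Recall that these are the minimal non-empty closed sets $K$ with $f_i(K)\subset K$ for all $i$.

\begin{corollary}\label{c:min}
For a typical IFS, a minimal set $K$ has positive volume if $\sum_i\min_K|\det Df_i|>1$, and zero volume if $\sum_i\max_K|\det Df_i|<1$.
\end{corollary}

The proof of Theorem~\ref{t:ac} has three parts. In Section~\ref{s:free} we show that a typical action is almost free at every point, in a quantitative sense. In Section~\ref{s:dim} we deduce Theorem~\ref{t:dim} from a transversality estimate for high moments, which holds for all initial points at once. This estimate loses a small power of the scale. In Section~\ref{s:smooth} we show that suitable pieces of the Markov operator damp high frequencies, and in Section~\ref{s:ac} we use this gain to absorb the loss. Examples are given in Section~\ref{s:ex}.

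Several ideas are borrowed. Perturbing a trajectory at its isolated points, on all scales, is a technique of Kaloshin and Hunt~\cite{KH}; see also~\cite{Ts2}. Foldings of graphs are due to Stallings~\cite{St}. The use of matrix concentration follows the proof of the Alon--Roichman theorem in~\cite{LR}. Absolute continuity is derived from large dimension together with decay of high frequencies in~\cite{Bo,Sh}, by different means.

\section{Preliminaries}

\subsection{Notation}
We normalize $\vol(M)=1$. For a word $w=w_1\dots w_n$ in the letters $1,\dots,s$, put
\[
 |w|=n,\qquad f_w=f_{w_n}\circ\dots\circ f_{w_1},\qquad J_w=|\det Df_w|,\qquad p_w=p_{w_1}\cdots p_{w_n}.
\]
The \emph{weight} of a set of words is the sum of the numbers $p_w$ over it. We write $p_*=\max p_i<1$. The \emph{path} $(x,w)$ is the sequence $x_0=x$, $x_j=f_{w_j}(x_{j-1})$. The free group on $s$ generators acts on $M$ through $F$.

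The Markov operator is $P\varphi=\sum p_i\,\varphi\circ f_i$. We shall use more general operators
\[
 T\varphi(x)=\sum_w q_w(x)\varphi(f_wx),\qquad T^*\psi=\sum_w\Big(\frac{q_w\psi}{J_w}\Big)\circ f_w^{-1},
\]
with finitely many bounded weights $q_w\ge0$. Here $T^*$ is the adjoint in $L^2(\vol)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:schur}
 \|T\varphi\|_2^2\le\|T\one\|_\infty\int|\varphi|^2\,T^*\one\,d\vol,\qquad
 \|T^*\varphi\|_2^2\le\|T^*\one\|_\infty\int|\varphi|^2\,T\one\,d\vol .
\end{equation}
The non-negative Laplacian is denoted by $\Delta$, and the Sobolev spaces by $H^{\pm1}$.

We need the matrix Khintchine inequality \cite[Theorem~4.1.1]{Tr}: for finitely many $d_1\times d_2$ matrices $A_c$ and independent fair signs $\xi_c$,
\begin{equation}\label{e:khin}
 \Exp\Big\|\sum_c\xi_cA_c\Big\|^{\phantom{2}}\le\sqrt{2\log(d_1+d_2)}\,\max\Big(\Big\|\sum_cA_c^*A_c\Big\|,\Big\|\sum_cA_cA_c^*\Big\|\Big)^{1/2}.
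\end{equation}

\subsection{Stationary measures and their pasts}
A stationary measure $\mu$ defines a stationary Markov chain $(\omega_i,x_i)_{i\in\bbZ}$. Here $x_i=f_{\omega_i}(x_{i-1})$ has law $\mu$, and $\omega_i$ has law $p$ and is independent of the past. If $\mu$ is ergodic, so is the chain~\cite{Kif}. Hence, for $u=\omega_{-k+1}\dots\omega_0$, almost surely
\begin{equation}\label{e:birkhoff}
 \tfrac1k\log p_u\to-H,\qquad \tfrac1k\log J_u(x_{-k})\to\chi\qquad(k\to\infty),
\end{equation}
and the same holds in forward time. The absolutely continuous and singular parts of $\mu$ both satisfy the stationarity equation. So an ergodic $\mu$ is either absolutely continuous or singular.

\begin{lemma}\label{l:upper}
Let $\mu$ be ergodic and $H+\chi<0$. Then $\mu$ is singular. If $d=1$, it is carried by a set of Hausdorff dimension at most $H/|\chi|$.
\end{lemma}

\begin{proof}
Fix small $\eps,\eta>0$. There is $C\ge1$ such that, with probability at least $1-\eta$, the words $w=\omega_1\dots\omega_n$ satisfy
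\[
 p_w\ge C^{-1}e^{-(H+\eps)n},\qquad J_w(x_0)\le Ce^{(\chi+\eps)n}\qquad\text{for all }n .
\]
At most $Ce^{(H+\eps)n}$ words of length $n$ occur. On this event $x_n$ therefore lies in a fixed set $A_n$ of volume at most $C^2e^{(H+\chi+2\eps)n}$. The set $\limsup A_n$ has zero volume and $\mu$-measure at least $1-\eta$.

For $d=1$, choose $r$ so that each $\log J_i$ oscillates by less than $\eps$ on arcs of length $Cr$. By induction on $n$, the map $f_w$ sends an arc of length $r$ containing $x_0$ to an arc of length at most $Cre^{(\chi+2\eps)n}$. So $A_n$ can be taken to be a union of $O(e^{(H+\eps)n})$ such arcs, and $\limsup A_n$ has dimension at most $(H+\eps)/(|\chi|-2\eps)$. Let $\eta\to0$, and then $\eps\to0$.
\end{proof}

\subsection{The random perturbation}
Fix a large integer $k_0$. For $k\ge k_0$ put
\[
 \rho_k=2^{-k},\qquad a_k=k^{-k},
\]
and choose a maximal $\rho_k$-separated set of points $z_c\in M$. We call the indices $c$ the \emph{cells of level $k$}. There are $O(\rho_k^{-d})$ of them, the balls $B(z_c,\rho_k)$ cover $M$, and the balls $B(z_c,10\rho_k)$ have bounded overlap.

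Let $\vartheta\colon\bbR^d\to[0,1]$ be smooth, equal to $1$ for $|z|\le3$ and to $0$ for $|z|\ge4$. For $|t|\le a_k$, define in normal coordinates at $z_c$
\[
 h_{c,t}(z)=z+\vartheta(z/\rho_k)\,t,
\]
and extend this map by the identity. Take independent random \emph{parameters} $t_{i,c}$, $1\le i\le s$, such that $t_{i,c}/a_k$ has a fixed smooth density supported in the unit ball. Let $h_i$ be the composition of all the maps $h_{c,t_{i,c}}$. Lower levels are applied first, and the cells of one level are taken in a fixed order.

By bounded overlap, the composition over level $k$ is $O(a_k\rho_k^{-r})$-close to the identity in $C^r$ for each $r\ge0$. These bounds are summable in $k$. So $h_i$ converges in $C^\infty$, uniformly in the parameters. It is as close to the identity as we like if $k_0$ is large, and so is every partial composition. The law $\bbP$ of $(h_1,\dots,h_s)$ is the measure in Definition~\ref{d:typical}.

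From now on we fix an IFS $F^0$ and put $f_i=h_i\circ f_i^0$. Let $L\ge2$ bound the Lipschitz constants of all $f_i^{\pm1}$ for all values of the parameters. Then $L^{-d}\le J_i\le L^d$, and the functions $\log J_i$ are uniformly Lipschitz. The letter $C$ denotes constants that do not depend on the scales or on the parameters.

\begin{lemma}\label{l:cell}
Let $c$ be a cell of level $k$, and let only $t=t_{i,c}$ vary.
\begin{enumerate}
\item[(a)] If $f_i(x)\notin B(z_c,5\rho_k)$ for some $t$, then $f_i$ does not depend on $t$ in a neighborhood of $x$.
\item[(b)] If $f_i(x)\in B(z_c,2\rho_k)$ for some $t$, then the law of $f_i(x)$ has a density bounded by $Ca_k^{-d}$, with Lipschitz constant at most $Ca_k^{-d-1}$.
\end{enumerate}
Moreover, a change of all the parameters of level $k$ changes $f_i^{\pm1}$ by at most $Ca_k$ in $C^0$, and by $o(1)$ in $C^1$ as $k\to\infty$.
\end{lemma}

\begin{proof}
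Write $f_i=h^+\circ h_{c,t}\circ h^-\circ f_i^0$, where $h^\pm$ do not depend on $t$. The map $h^+$ moves points by at most $Ca_k\ll\rho_k$, and it is uniformly $C^2$ together with its inverse. Put $y=h^-f_i^0(x)$. In case (a), $y$ lies outside the closed ball of radius $4\rho_k$ about $z_c$. In case (b), $y\in B(z_c,3\rho_k)$, so $f_i(x)=h^+(y+t)$ for all $t$. The last claim follows from the bounds for level $k$.
\end{proof}

\section{Questions}
Our results leave several problems open. Theorem~\ref{t:ac} says nothing when $H+\chi=0$, although such measures have full dimension by Theorem~\ref{t:dim}. For $d\ge2$ the bound $\alpha(\mu)$ uses only the sum of the exponents, and it is not sharp in general.

\begin{question}
For a typical IFS, is the dimension of each ergodic stationary measure given by the Kaplan--Yorke formula, with $H$ added to the partial sums of the exponents?
\end{question}

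The proofs use independent parameters on all scales. They do not apply to finite-dimensional families, such as the family $F+\delta$ by which circle maps are perturbed in~\cite{KKO}.

\begin{question}
Let $F$ be a typical IFS on the circle. Does the conclusion of Theorem~\ref{t:ac} hold for $F+\delta$ for \emph{all} $\delta$ outside a set of small Hausdorff dimension? What happens for families of projective maps?
\end{question}

Finally, Corollary~\ref{c:min} is much weaker than the alternative of~\cite{KKO}.

\begin{question}
Let $d\ge2$ and $|\det Df_i|>1/s$ for all $i$. Do the minimal sets of a typical IFS have non-empty interior? Is a $C^\infty$-generic such system minimal when it has no absorbing domain?
\end{question}

\section{The structure of close returns}\label{s:free}

\begin{definition}
An IFS is \emph{$(b,\sigma)$-free} if, for every $x\in M$, the elements of the free group that have length at most $2b$ and move $x$ by at most $\sqrt\sigma$ lie in one cyclic subgroup.
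\end{definition}

In a free group this is equivalent to saying that these elements commute pairwise.

\begin{proposition}\label{p:free}
Almost surely, for every $C$ and all small $\sigma$, the system $F$ is $(b,\sigma)$-free for all $b\le C(\log\log(1/\sigma))^2$.
\end{proposition}

\subsection{Patterns}
A \emph{pattern} is a finite connected directed graph whose edges are labelled by $1,\dots,s$. Its \emph{rank} is that of its fundamental group. It is \emph{folded} if no two edges with the same label have the same origin or the same end. Reading labels maps the fundamental group to the free group, and this map is injective for a folded pattern. Any pattern can be folded by successively identifying offending pairs of edges, and this does not change the image of the fundamental group~\cite{St}.

A \emph{proper quotient} of a folded pattern is obtained by identifying two distinct vertices and then folding. The image of the fundamental group can only grow under this operation. So a proper quotient of a pattern of rank at least $2$ has rank at least $2$.

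A \emph{realization with precision $\delta$} assigns points $x_v\in M$ to the vertices so that $d(f_ix_v,x_{v'})\le\delta$ for each edge $v\to v'$ with label $i$. The points need not be distinct. The two vertices that are identified in a fold have points at distance at most $2L\delta$. Identifying any two vertices whose points are this close, and keeping one of the points, multiplies the precision by at most $1+2L(L+1)\le5L^2$.

\begin{lemma}\label{l:sep}
Almost surely, for all large $k$ and all $N\le k$, no folded pattern of rank $2$ with $N$ vertices has a realization with precision $a_k^{(s+4)N}$ whose points are pairwise more than $2^{-k/2}$ apart.
\end{lemma}

\begin{proof}
Write $a=a_k$, $\rho=\rho_k$ and $\delta=a^{(s+4)N}$. Such a pattern has $N+1$ edges. Moving the points to a fixed $\delta$-net gives a realization with precision $(L+2)\delta$ whose points are more than $12\rho$ apart.

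Fix the pattern and the points of the net. For each vertex $v$ choose a cell $c(v)$ of level $k$ with $x_v\in B(z_{c(v)},\rho)$. The balls $B(z_{c(v)},5\rho)$ are disjoint. Assign the parameter $t_{i,c(v')}$ to the edge $v\to v'$ with label $i$. Different edges get different parameters, because the pattern is folded. Condition on all the parameters that are not assigned. By Lemma~\ref{l:cell}, the event $d(f_ix_v,x_{v'})\le(L+2)\delta$ then depends only on the parameter of its own edge, and has probability at most $C\delta^da^{-d}$.

There are at most $(N+1)^{sN}$ patterns and $(C\delta^{-d})^N$ choices of points. So, for large $k$, the probability that some realization exists is at most
\[
 (N+1)^{sN}C^{2N+1}\delta^da^{-d(N+1)}\le a^N .
\]
These bounds are summable over $N$ and $k$. Apply the Borel--Cantelli lemma.
\end{proof}

Thus any very precise realization forces a proper quotient, with some loss of precision. To keep the total loss small, we need to know that quotients shrink quickly. The next lemma is purely combinatorial, and we prove it in Appendix~\ref{s:chains}.

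\begin{lemma}\label{l:chain}
Let $G_0,\dots,G_T$ be folded patterns, each a proper quotient of the previous one. Suppose that $G_0,\dots,G_{T-1}$ have rank $2$ and that $G_0$ has $E$ edges. If $G_T$ has rank at least $3$, or if $2^T>4E^2$, then $G_T$ contains a pattern of rank $2$ with at most $5E/6$ edges.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:free}]
Assume the conclusion of Lemma~\ref{l:sep}. Let $\sigma$ be small, and put $\tau=\frac14\log(1/\sigma)$. Suppose that two non-commuting elements of length at most $2b$ move $x$ by at most $\sqrt\sigma$. They give a wedge of two loops, realized with precision $L\sqrt\sigma$. Fold it and pass to a subgraph. We get a folded pattern of rank $2$ with at most $4b\le(\log\tau)^3$ edges, realized with precision $L(5L^2)^{4b}\sqrt\sigma\le e^{-\tau}$.

Consider any folded pattern of rank $2$ with $N$ vertices and at most $(\log\tau)^3$ edges, realized with precision $e^{-\theta}$, where $\sqrt\tau\le\theta\le\tau$. Put $k=\lfloor\theta/(\log\tau)^{9/2}\rfloor$. Then $k$ is large, $N\le k$, and $e^{-\theta}\le a_k^{(s+4)N}$. By Lemma~\ref{l:sep}, two points of the realization are within $2^{-k/2}$ of each other. Identifying them and folding, we realize a proper quotient with precision
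\[
 (5L^2)^N2^{-k/2}\le\exp\big(-\theta/(\log\tau)^5\big).
\]

Repeat this step. By Lemma~\ref{l:chain}, after $O(\log\log\tau)$ steps we can pass to a pattern of rank $2$ with at most $5/6$ as many edges, and start again. After $O((\log\log\tau)^2)$ steps in all, we reach a pattern of rank $2$ with fewer than two edges, which is absurd. During these steps $\theta$ is divided by at most $\exp(O((\log\log\tau)^3))\le\sqrt\tau$, so all of them are legitimate.
\end{proof}

\subsection{Short paths}
Consider a path $x_0,\dots,x_n$ and a scale $\sigma$. A time $j\ge1$ is a \emph{return} if $x_j$ is within $\sigma$ of an earlier point of the path. It is \emph{private} if $x_j$ is more than $\sigma$ away from all the other points of the path.

\begin{lemma}\label{l:short}
Let $F$ be $(b,\sigma)$-free, and let $4L^{2b}\sqrt\sigma\le1$. Then, for all $x,y\in M$ and every $p$:
\begin{enumerate}
\item[(a)] for each $l\le b$, at most $4b+1$ words of length $l$ send some point within $\sigma$ of $x$ to a point within $\sigma$ of $y$;
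\item[(b)] the words of length $b$ whose path from $x$ has at least $t$ returns have weight at most $p_*^t$;
\item[(c)] for even $b$, the words of length $b$ for which the time $b/2$ is not private have weight at most $b(4b+1)p_*^{b/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Gamma$ be the cyclic subgroup given by freeness at $x$. It has at most $4b+1$ elements of length at most $2b$. If $w,w'$ are as in (a), then $f_w^{-1}f_{w'}$ moves $x$ by at most $4L^{2b}\sigma\le\sqrt\sigma$. So the corresponding element lies in $\Gamma$, which proves (a).

A word $w$ also traces a directed path $g_j\Gamma$ in the Schreier graph of the cosets of $\Gamma$, where $g_j$ is the group element given by its first $j$ letters. If $d(x_i,x_j)\le\sigma$, then $g_i^{-1}g_j$ moves $x$ by at most $L^b\sigma$, so $g_i\Gamma=g_j\Gamma$. The Schreier graph has at most one embedded cycle, because its fundamental group is cyclic. A directed path never backtracks. Hence a closed directed path runs around this cycle, and a directed path that leaves the cycle never comes back to it.

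If some word has a return, the cycle is thus directed and has length at most $b$. Each return is the end of a step along the cycle. These steps are consecutive and start when the path first meets the cycle. Each of them has conditional probability at most $p_*$. This proves (b).

If the time $b/2$ is not private, then $g_{b/2}\Gamma$ is one of at most $b$ vertices of the cycle. Each vertex is reached by at most $4b+1$ words of length $b/2$. This proves (c).
\end{proof}

\section{Dimension}\label{s:dim}

For paths of length $n$ we use in this section the scales
\[
 k=\lceil\sqrt n\,\rceil,\qquad\rho=\rho_k,\qquad a=a_k,\qquad\sigma=\sqrt\rho,\qquad b=\lceil(\log n)^2\rceil .
\]
Both $1/\rho$ and $1/a$ are $e^{o(n)}$. By Proposition~\ref{p:free}, almost surely Lemma~\ref{l:short} applies to $(b,\sigma)$ for all large $n$. A path of length $n$ is \emph{$\kappa$-regular} if at most $\kappa^2n$ of its times fail to be private at scale $\sigma$. For $\delta\le1$ put
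\[
 \Psi_\delta(x,w)=\max_u\ p_u\min\Big(1,\frac{\delta^d}{J_u(x_{n-|u|})}\Big),
\]
where $u$ runs over the suffixes of $w$, including the empty one.

\begin{proposition}\label{p:frost}
Almost surely, for every $\eps>0$ and every $p$, there are $\kappa,c>0$ such that the following holds for all large $n$ and all $x\in M$.
\begin{enumerate}
\item[(i)] The words of length $n$ whose path from $x$ is not $\kappa$-regular have weight at most $e^{-cn}$.
\item[(ii)] For all $y\in M$, $\delta\in[e^{-n},1]$ and $\beta>0$, the words $w$ of length $n$ such that
\begin{equation}\label{e:adm}
 (x,w)\text{ is $\kappa$-regular},\qquad f_wx\in B(y,\delta),\qquad\Psi_\delta(x,w)\le\beta
\end{equation}
have weight at most $e^{\eps n}(\beta+p_*^n)$.
\end{enumerate}
\end{proposition}

We first deduce the dimension estimate, and prove the proposition in the next two subsections.

\begin{corollary}\label{c:frost}
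Almost surely, for every $p$, every ergodic stationary $\mu$ and every $\eps>0$, there is a measure $\mu'\le\mu$ of mass at least $1-\eps$ such that $\mu'(B(y,\delta))\le\delta^{\alpha(\mu)-\eps}$ for all $y$ and all small $\delta$.
\end{corollary}

\begin{proof}
Take $A\ge1$ with $p_*^A\le e^{-d}$, and put $\delta_n=e^{-n/A}$. Note that
\[
 \sup_{t\ge0}e^{-Ht}\min(1,\delta^de^{-\chi t})=\delta^{\alpha(\mu)} .
\]
By~\eqref{e:birkhoff}, the path of the chain from $x_{-n}$ to $x_0$ almost surely has $\Psi_{\delta_n}\le\delta_n^{\alpha(\mu)-\eps/3}$ for all large $n$. Apply Proposition~\ref{p:frost} with $\eps/(3A)$. By (i) and the Borel--Cantelli lemma, this path is also $\kappa$-regular for all large $n$.

Choose $n_0$ so that both properties hold for all $n\ge n_0$ on an event of probability at least $1-\eps$. Let $\mu'$ be the law of $x_0$ restricted to this event. Integrating (ii) over $x=x_{-n}$ gives $\mu'(B(y,\delta_n))\le2\delta_n^{\alpha(\mu)-2\eps/3}$. The ratio of consecutive $\delta_n$ is constant, so the claim follows.
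\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:dim}]
The lower bound follows from Corollary~\ref{c:frost} and the mass distribution principle. The upper bound on the circle is Lemma~\ref{l:upper} if $H+\chi<0$, and is trivial otherwise.
\end{proof}

\subsection{Counting paths}
Both statements of this subsection follow from $(b,\sigma)$-freeness, with no further use of the random parameters.

\begin{proof}[Proof of Proposition~\ref{p:frost}(i), for any fixed $\kappa$]
The points of a path at the times that are not returns are $\sigma$-separated. If such a time is not private, its point is within $\sigma$ of the point at a later time, which is a return. Each return serves at most $K$ such times, where $K$ is a packing constant of $M$. So it suffices to show that paths with more than $4\kappa'n$ returns have exponentially small weight, where $\kappa'=\kappa^2/(4K+4)$.

Cut the path into blocks of length $b$ and a shorter remainder. Put $t=\lceil\kappa'b\rceil$. Call a block \emph{bad} if it has at least $t$ returns as a path in its own right, or if after $t$ or more of its steps it comes within $\sigma$ of a point preceding the block. By Lemma~\ref{l:short}(a,b), the conditional probability that a block is bad, given the earlier letters, is at most
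\[
 p_*^t+bn(4b+1)p_*^t\le e^{-c'b},
\]
with $c'>0$, because $\log n=o(b)$. A block that is not bad contains at most $2t$ returns. So, for large $n$, a path with more than $4\kappa'n$ returns has at least $\kappa'n/b$ bad blocks. This has probability at most $2^{n/b}e^{-c'\kappa'n}$.
\end{proof}

Put $m=\lceil\kappa n\rceil$. In the rest of this section, constants in exponents depend only on $s$, $d$ and $L$.

\begin{lemma}\label{l:shadow}
Let $n$ be large, and let $Z\subset M$ have at most $n^2$ points. Consider the words of length $m$ for which some path is within $\sigma$ of $Z$ at all but at most $\kappa m$ of the times $1,\dots,m$. There are at most $e^{C\kappa m}$ such words.
\end{lemma}

\begin{proof}
Some residue class modulo $b$ contains at most $\kappa m/b$ exceptional times. The times in this class cut the word into at most $m/b$ pieces of length $b$ and two end pieces of length at most $b$. At most $2\kappa m/b$ of the former have an exceptional endpoint. By Lemma~\ref{l:short}(a), each of the others is one of at most $n^4(4b+1)$ words. So the number of words is at most
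\[
 b\,2^{m/b}\big(n^4(4b+1)\big)^{m/b}s^{2\kappa m+2b}=\exp\big((2\kappa\log s+o(1))m\big).\qedhere
\]
\end{proof}

\subsection{Transversality}

\begin{proof}[Proof of Proposition~\ref{p:frost}(ii)]
We may take $\eps$ and $p$ rational. Indeed, if $|\log(p_i/p_i')|\le\eps/4$ for all $i$, then passing from $p$ to $p'$ changes $p_w$, $\Psi_\delta$ and $p_*^n$ by factors at most $e^{\eps n/4}$, and regularity does not involve $p$. We may also assume that $\delta^d\le\beta\le1$. Losing a constant factor, we take $\delta$ and $\beta$ to be integer powers of $e$. The small number $\kappa$ is chosen at the end.

Let $u$ be a word whose length is a multiple of $m$. Denote by $X(u)$ the weight of the words $w$ of length $n$ that satisfy~\eqref{e:adm} and end with $u$. We claim that almost surely, for all large $n$, all $x,y,\delta,\beta$, and $|u|\le n-m$,
\begin{equation}\label{e:rec}
 X(u)\le e^{C\kappa n}\beta+W,\qquad\text{where } W=e^{C\kappa m}\max_{|u'|=m}X(u'u).
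\end{equation}
This is enough. Start from the empty word and apply \eqref{e:rec} $\lfloor n/m\rfloor\le1/\kappa$ times. The last words reached satisfy $X(u)\le p_*^{n-m}\le s^mp_*^n$. We get $X(\varnothing)\le e^{C'\kappa n}(\beta+p_*^n)$ for large $n$, and we choose $\kappa$ with $C'\kappa<\eps$.

If $p_u\le\beta$, then \eqref{e:rec} is trivial. Otherwise every word counted in $X(u)$ satisfies
\begin{equation}\label{e:jac}
 J_u(x_{n-|u|})\ge\delta^dp_u/\beta .
\end{equation}
Call the $m$ times $j$ with $n-|u|-m<j\le n-|u|$ the \emph{window}. Fix a large integer $q$. A tuple of words $w^1,\dots,w^q$ of length $n$ is \emph{independent} at a given scale if, for each $i$, the path $(x,w^i)$ has a time in the window at which its point is farther than this scale from its own other points and from all points of the paths $(x,w^1),\dots,(x,w^{i-1})$.

\emph{A lower bound for the weight of independent tuples.}
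Suppose that $w^1,\dots,w^{i-1}$ have been chosen, and let $Z$ be the set of points of their paths. Then $|Z|\le q(n+1)\le n^2$. Let $w$ be counted in $X(u)$, and suppose that it cannot serve as $w^i$ at scale $\sigma$. Then its path is within $\sigma$ of $Z$ at each private time in the window. By regularity, the window contains at most $\kappa^2n\le\kappa m$ other times. So the block $u'$ of $w$ that precedes $u$ is one of the words in Lemma~\ref{l:shadow}, and such words $w$ have total weight at most $W$. Consequently, the independent $q$-tuples of words counted in $X(u)$ have total product weight at least $(X(u)-W)_+^q$.

Replace $x$ and $y$ by nearby points of fixed nets with meshes $(2eL)^{-n}$ and $\delta$. The paths move by at most $(2e)^{-n}$. The tuples remain independent at scale $6\rho$, their paths end in $B(y,3\delta)$, and \eqref{e:jac} holds up to a factor $2$. For net points $x,y$, let $I$ be the total product weight of all $q$-tuples of words ending with $u$ that have these three properties. It remains to bound $I$ from above.

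\emph{An upper bound in expectation.}
Fix the words $w^1,\dots,w^q$. Let $E_i$ be the event that the first $i$ of them have the three properties. On $E_q$ there are a time $j$ in the window and a cell $c$ of level $k$ such that:
\begin{itemize}
\item the last path is in $B(z_c,\rho)$ at time $j$, and outside $B(z_c,5\rho)$ at all other times;
\item the first $q-1$ paths avoid $B(z_c,5\rho)$.
\end{itemize}
Fix $j$ and $c$, and condition on all the parameters except $t=t_{w^q_j,c}$. By Lemma~\ref{l:cell}(a), the intersection of $E_{q-1}$ with the second condition does not depend on $t$.

The same lemma describes the last path for all $t$ that satisfy the first condition. The point $x_{j-1}$ does not depend on $t$. Also $x_n=g(x_j)$, where $g$ is the composition of the last $n-j$ maps taken with $t=0$, and the derivative along the path is that of $g$. Therefore, on $E_q$, the point $x_j$ lies in the set
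\[
 \big\{z:\ g(z)\in B(y,3\delta),\ |\det Dg(z)|\ge L^{-dm}\delta^dp_u/(2\beta)\big\}.
\]
This set does not depend on $t$. By a change of variables, its volume is at most $CL^{dm}\beta/p_u$. Using Lemma~\ref{l:cell}(b) and summing over $j$ and $c$, we get
\[
 \bbP(E_q)\le Cn\rho^{-d}a^{-d}L^{dm}\,\frac{\beta}{p_u}\,\bbP(E_{q-1}).
\]
Iterate this, and sum over the tuples. The words ending with $u$ have weight $p_u$, so $\Exp I\le(e^{C\kappa n}\beta)^q$ for large $n$.

By Markov's inequality, $I\le(e^{(C+1)\kappa n}\beta)^q$ except with probability $e^{-\kappa qn}$. There are at most $e^{C_0n}$ choices of $x,y,u,\delta,\beta$, with $C_0$ independent of $q$. Take $q>(C_0+1)/\kappa$. By the Borel--Cantelli lemma, almost surely the bound holds for all these choices and all large $n$. Together with the lower bound, it gives~\eqref{e:rec}.
\end{proof}

\section{Smoothing of high frequencies}\label{s:smooth}

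The operator $P$ may increase $L^2$ norms, so we split a power of it into a good and a bad part. Fix a countable family $\mathcal W$ of smooth functions $M\to[0,1]$ with the following property: for any compact subset of an open set $U$, some $g\in\mathcal W$ equals $1$ on the compact set and has support in $U$. Put $R_N=(P^*)^N\one$.

\begin{definition}
A \emph{cutoff} for $(F,p)$ consists of rational numbers $\gamma,\eps$ with $0<100\eps\le\gamma<\log(1/p_*)$, an integer $N\ge1/\eps$, and functions $g_w\in\mathcal W$, $|w|=N$, such that
\[
 \supp g_w\subset U_w:=\big\{x:\ p_w<e^{-\gamma N}J_w(x),\ \ R_N(f_wx)<e^{\eps N}\big\}.
\]
\end{definition}

There are countably many possible data. For fixed data, being a cutoff is an open condition on $(F,p)$, with the $C^1$ topology on $F$. Given a cutoff, put
\[
 T_0\varphi(x)=\sum_{|w|=N}p_wg_w(x)\varphi(f_wx),\qquad T_1=P^N-T_0,\qquad\Lambda=e^{\gamma N}L^{dN}.
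\]
For $\pi\in\{0,1\}^l$ put $T_\pi=T_{\pi_1}\cdots T_{\pi_l}$, and let $|\pi|$ be the number of ones in $\pi$. The operator $T_\pi$ is a sum over the words of length $b=lN$, with weights $0\le q_w\le p_w$. We have $T_0^*\one\le e^{\eps N}$ and $T_1^*\one\le L^{dN}$. Hence
\begin{equation}\label{e:Tpi}
 T_\pi\one\le1,\qquad T_\pi^*\one\le e^{\eps b}\Lambda^{|\pi|},\qquad q_w/J_w\le e^{-\gamma b}\Lambda^{|\pi|}.
\end{equation}

Let $\Pi_j$ be the spectral projection of $\sqrt\Delta$ to the interval $[2^{j/2},2^{3j/2}]$. In this section we use the scales
\[
 l=2\lceil(\log j)^2\rceil,\quad b=lN,\quad k=\lceil\sqrt j\,\rceil,\quad\rho=\rho_k,\quad a=a_k,\quad\sigma=\sqrt\rho .
\]
For any constant $C$ and large $j$ we have $C^ba\ll\rho$ and $C^ba^{-d-1}=2^{o(j)}$. Also $jb^C=e^{o(b)}$.

\begin{proposition}\label{p:smooth}
Almost surely, for every $p$, every cutoff for $(F,p)$, all large $j$ and all $\pi\in\{0,1\}^l$,
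\[
 \|T_\pi\Pi_j\|_{L^2\to L^2}\le\Lambda^{|\pi|}e^{-\gamma b/5}.
\]
\end{proposition}

We deduce this from an estimate in which only one level is random.

\begin{lemma}\label{l:Exp}
Fix $p$ and the data $\gamma,\eps,N,(g_w)$, and let $j$ be large. Fix the parameters of all levels other than $k$. Suppose that, for all values of the parameters of level $k$, the data form a cutoff and $F$ is $(b,\sigma)$-free. Let $T$ be obtained from $T_\pi$, $\pi\in\{0,1\}^l$, by keeping only the terms from a fixed set of words. Then
\[
 \Exp\|T\Pi_j\|\le\Lambda^{|\pi|}e^{(\eps-\gamma/4)b}.
\]
The required size of $j$ does not depend on the fixed parameters, on $\pi$, or on the set of words.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
First fix the data and a rational vector $p$. The \emph{type} of a word is the vector of the numbers of occurrences of its letters. There are at most $(b+1)^s$ types, and $2^l\le e^{0.7\eps b}$ sequences $\pi$. Apply Lemma~\ref{l:Exp} to the words of each type. The hypothesis of the lemma does not involve level $k$. By Markov's inequality, the probability that it holds and yet
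\begin{equation}\label{e:type}
 \|T\Pi_j\|\le\Lambda^{|\pi|}e^{(3\eps-\gamma/4)b}
\end{equation}
fails for some $\pi$ and some type is at most $(b+1)^se^{-\eps b}$. This is summable in $j$.

Almost surely, if the data form a cutoff for $(F,p)$, then the hypothesis holds for all large $j$. For the cutoff condition this follows from openness. For freeness, note that $F$ is $(b,\sqrt\sigma)$-free by Proposition~\ref{p:free}, while level $k$ changes the action of elements of length at most $2b$ by at most $C^ba$. So \eqref{e:type} holds for all large $j$.

Now let $p$ be arbitrary. Choose a rational $p'$ so close to $p$ that the data form a cutoff for $(F,p')$ and $p_i\le e^\eps p_i'$ for all $i$. The ratio $p_w/p_w'$ depends only on the type of $w$. Hence $T_\pi$ is a combination of at most $(b+1)^s$ operators satisfying~\eqref{e:type}, with coefficients at most $e^{\eps b}$. It remains to note that $5\eps-\gamma/4\le-\gamma/5$.
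\end{proof}

\subsection{Decoupling the cells}

\begin{proof}[Proof of Lemma~\ref{l:Exp}]
Put $\Theta=e^{(\eps-\gamma/2)b}\Lambda^{|\pi|}$. Let $\bar x_i$ be the path $(x,w)$ of the system in which the parameters of level $k$ are zero. For all values of these parameters,
\begin{equation}\label{e:close}
 d(x_i,\bar x_i)\le C^ba<\rho,\qquad 0\le i\le b .
\end{equation}
Call the pair $(x,w)$ \emph{good} if the time $b/2$ is private at scale $\sigma$ for the path $(\bar x_i)$. Write $T=T_{\rm good}+T_{\rm bad}$ accordingly. By Lemma~\ref{l:short}(c), \eqref{e:Tpi} and~\eqref{e:schur}, and because $p_*<e^{-\gamma}$,
\begin{equation}\label{e:bad}
 \|T_{\rm bad}\|^2\le b(4b+1)\Theta .
\end{equation}

For a good pair, let $c(x,w)$ be the first cell $c$ of level $k$ with $\bar x_{b/2}\in B(z_c,\rho)$. Let $\mathcal N(x,w)$ be the set of the other cells $c'$ of level $k$ such that some $\bar x_i$ lies in $B(z_{c'},6\rho)$. It has at most $Cb$ elements. These objects do not depend on the parameters of level $k$.

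By~\eqref{e:close} and Lemma~\ref{l:cell}(a), the only parameters of level $k$ that affect the path $(x_i)$ are those of $c=c(x,w)$ and of the cells in $\mathcal N(x,w)$. Moreover, the path is in $B(z_c,2\rho)$ at time $b/2$ and outside $B(z_c,5\rho)$ at all other times.

Choose an auxiliary random set $\mathcal C$ of cells of level $k$, including each cell independently with probability $1/b$. A good pair is \emph{selected} if $c(x,w)\in\mathcal C$ and $\mathcal N(x,w)\cap\mathcal C=\varnothing$. This has probability
\[
 r(x,w)=b^{-1}(1-1/b)^{|\mathcal N(x,w)|}\ge1/(Cb).
\]
For $c\in\mathcal C$ define
\[
 S_c\varphi(x)=\sum_w\frac{q_w(x)}{r(x,w)}\,\varphi(f_wx),
\]
where the sum is over the words $w$ kept in $T$ such that $(x,w)$ is selected and $c(x,w)=c$. Then $T_{\rm good}$ is the average of $\sum_{c\in\mathcal C}S_c$ over $\mathcal C$.

Now fix $\mathcal C$ and the parameters of the cells outside $\mathcal C$. The operator $S_c$ depends only on $t_c=(t_{1,c},\dots,t_{s,c})$. So the operators $S_c$ are independent. We shall prove in the next subsection that
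\begin{equation}\label{e:meanvar}
 \Big\|\sum_c\Exp S_c\Pi_j\Big\|\le2^{-j/3},\qquad
 \Exp\Big\|\sum_c(S_c-\Exp S_c)\Pi_j\Big\|\le Cb^2\sqrt{j\Theta}.
\end{equation}
Averaging over what was fixed and adding~\eqref{e:bad}, we get
\[
 \Exp\|T\Pi_j\|\le2^{-j/3}+Cb^2\sqrt{j\Theta}\le\Lambda^{|\pi|}e^{(\eps-\gamma/4)b}
\]
for large $j$. This proves the lemma, given~\eqref{e:meanvar}.
\end{proof}

\subsection{The mean and the fluctuation}

\begin{proof}[Proof of~\eqref{e:meanvar}]
Consider a selected pair with $c(x,w)=c$, and let $t_c$ vary. The points before time $b/2$ do not move. By Lemma~\ref{l:cell}(b), the point $x_{b/2}$ has a density with Lipschitz norm at most $Ca^{-d-1}$. The rest of the path is the path of $x_{b/2}$ for the system with $t_c=0$. The weight $q_w(x)/p_w$ is thus a function of $x_{b/2}$ with Lipschitz norm at most $C^b$. Since the maps are $C^2$, a change of variables gives
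\[
 \Exp\big[q_w(x)\varphi(f_wx)\big]=p_w\int\varphi\,G\,d\vol,\qquad\|G\|_{H^1}\le C^ba^{-d-1}.
\]
Sum over $w$. For every $x$ we obtain
\[
 \Big|\sum_c\Exp S_c\varphi(x)\Big|\le Cb\,C^ba^{-d-1}\|\varphi\|_{H^{-1}} .
\]
On the range of $\Pi_j$ we have $\|\varphi\|_{H^{-1}}\le2^{-j/2}\|\varphi\|_2$. This proves the first estimate.

For the second one, symmetrization bounds the expectation by $2\Exp\|\sum\xi_cS_c\Pi_j\|$, with independent signs $\xi_c$. Condition on the parameters. The range of $\Pi_j$ has dimension $2^{O(j)}$, and so has the sum of its images under the operators $S_c$. By~\eqref{e:khin}, it is enough to show that $\|\sum S_c^*S_c\|$ and $\|\sum S_cS_c^*\|$ are at most $Cb^3\Theta$. By~\eqref{e:schur}, these norms are bounded by
\begin{equation}\label{e:two}
 \max_c\|S_c\one\|_\infty\,\Big\|\sum_cS_c^*\one\Big\|_\infty
 \qquad\text{and}\qquad
 \max_c\|S_c^*\one\|_\infty\,\Big\|\sum_cS_c\one\Big\|_\infty .
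\end{equation}
The weights of $\sum S_c$ are at most $Cb$ times those of $T_\pi$. So \eqref{e:Tpi} gives
\[
 \sum_cS_c\one\le Cb,\qquad\sum_cS_c^*\one\le Cb\,e^{\eps b}\Lambda^{|\pi|}.
\]
Let $\pi',\pi''$ be the two halves of $\pi$, and let $B=B(z_c,2\rho)$. The weights of $S_c$ are at most $Cb$ times those of $T_{\pi'}\one_BT_{\pi''}$. By Lemma~\ref{l:short}(a), at most $4b+1$ words of length $b/2$ send a given point into $B$, and at most $4b+1$ send some point of $B$ to a given point. With~\eqref{e:Tpi}, this gives
\[
 S_c\one\le Cb^2p_*^{b/2},\qquad
 S_c^*\one\le Cb^2\cdot e^{\eps b/2}\Lambda^{|\pi'|}\cdot e^{-\gamma b/2}\Lambda^{|\pi''|}.
\]
Both products in~\eqref{e:two} are therefore at most $Cb^3\Theta$.
\end{proof}

\section{Absolute continuity}\label{s:ac}

We now prove Theorem~\ref{t:ac}. Its second assertion is contained in Lemma~\ref{l:upper}. Fix $F$ satisfying the conclusions of Propositions~\ref{p:frost} and~\ref{p:smooth}, a vector $p$, and an ergodic stationary measure $\mu$ with $H+\chi>0$. It suffices to find a non-zero absolutely continuous measure that is dominated by $\mu$.

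\subsection{Choosing the cutoff}
Take rational numbers $\gamma,\eps>0$ with
\begin{equation}\label{e:gamma}
 \gamma<\min\big(H+\chi,\log(1/p_*)\big),\qquad100\eps\max(1,\gamma+d\log L)\le\gamma .
\end{equation}

\begin{lemma}\label{l:cutoff}
There is a cutoff with these $\gamma,\eps$ such that $\int T_0\one\,d\mu\ge1-\eps$.
\end{lemma}

\begin{proof}
By the choice of $\mathcal W$, it suffices to show that $\sum_{|w|=N}p_w\mu(U_w)\to1$ as $N\to\infty$. The first condition in the definition of $U_w$ holds with probability tending to $1$, by~\eqref{e:birkhoff}. By stationarity, the second one fails with probability $\mu(Y_N)$, where $Y_N=\{R_N\ge e^{\eps N}\}$.

The function $R_N$ has integral $1$. Its logarithm has Lipschitz constant at most $C_2^N$, where $C_2>1$ does not depend on $N$. For $\delta=C_2^{-N}$, the $\delta$-neighborhood of $Y_N$ therefore has volume at most $e^{1-\eps N}$. So $Y_N$ is covered by $C\delta^{-d}e^{-\eps N}$ balls of radius $\delta$. Since $\alpha(\mu)=d$, Corollary~\ref{c:frost} gives, for each $\eta>0$ and large $N$,
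\[
 \mu(Y_N)\le\eta+CC_2^{\eta N}e^{-\eps N}.
\]
As $\eta$ is arbitrarily small, $\mu(Y_N)\to0$.
\end{proof}

Fix such a cutoff. By~\eqref{e:gamma},
\begin{equation}\label{e:Lambda}
 \Lambda^{2\eps}\le e^{\gamma N/50},\qquad2\le e^{\gamma N/100}.
\end{equation}

Cut the past of the stationary chain into blocks. Block number $r\ge1$ leads from $x_{-rN}$ to $x_{-(r-1)N}$ along some word $w$. Give it a mark $e_r\in\{0,1\}$, which equals $0$ with probability $g_w(x_{-rN})$. The marks are independent given the chain. The sequence $(e_r)$ is stationary, and its mean is at most $\eps$. By the maximal ergodic inequality, the event
\[
 G=\{e_1+\dots+e_r\le2\eps r\ \text{ for all }r\ge1\}
\]
has probability at least $1/2$. Let $\nu\le\mu$ be the law of $x_0$ restricted to $G$. We shall show that $\nu$ is absolutely continuous.

\subsection{The estimate at one scale}
Put $Q_j=\exp(-4^{-j}\Delta)$. It is enough to find $c>0$ such that, for large $j$,
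\begin{equation}\label{e:goal}
 \Big|\int\varphi\,d\nu\Big|\le2^{-cj}\qquad\text{whenever }\varphi=(Q_{j+1}-Q_j)\psi,\ \ \|\psi\|_\infty\le1 .
\end{equation}
Indeed, the densities $Q_j\nu$ then form a Cauchy sequence in $L^1$, and they converge weakly to $\nu$. By the spectral theorem and the gradient estimate for the heat kernel, these functions $\varphi$ satisfy
\[
 \|\varphi\|_\infty\le2,\qquad\Lip\varphi\le C2^j,\qquad\|\varphi\|_{H^{-1}}\le C2^{-j}.
\]

Let $l$ and $b$ be as in Section~\ref{s:smooth}. Put $n=b\lfloor\eps_1j/b\rfloor$ and $r=n/N$, where the small constant $\eps_1>0$ is chosen below. Let $\pi$ run over the values of $(e_r,\dots,e_1)$ that are compatible with $G$. There are at most $2^r\le e^{\gamma n/100}$ of them, and $\Lambda^{|\pi|}\le e^{\gamma n/50}$ by~\eqref{e:Lambda}.

Let $\mu_\pi$ be the law of $x_{-n}$ restricted to the event
\begin{equation}\label{e:deep}
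 |\pi|+e_{r+1}+\dots+e_{r+i}\le2\eps(r+i)\qquad\text{for all }i\ge0 .
\end{equation}
This event concerns only the times up to $-n$. By the Markov property,
\begin{equation}\label{e:split}
 \int\varphi\,d\nu=\sum_\pi\int T_\pi\varphi\,d\mu_\pi .
\end{equation}

\emph{The functions $T_\pi\varphi$ are small.}
The operators $T_0$ and $T_1$ are bounded on $L^2$, on $H^{\pm1}$ and on Lipschitz functions, because the weights and the Jacobians are Lipschitz. Write $T_\pi$ as a product of $n/b$ operators of the kind considered in Proposition~\ref{p:smooth}, and apply them to $\varphi$ one at a time. Each intermediate function $\varphi'$ satisfies
\[
 \|(1-\Pi_j)\varphi'\|_2\le C\big(2^{-3j/2}\|\varphi'\|_{H^1}+2^{j/2}\|\varphi'\|_{H^{-1}}\big)\le C^n2^{-j/2}.
\]
So the proposition applies at each step up to this error. We obtain a constant $C_1$, independent of $\eps_1$, such that
\begin{equation}\label{e:small}
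 \|T_\pi\varphi\|_2\le2e^{\gamma n/50-\gamma n/5}+C_1^n2^{-j/2},\qquad\Lip(T_\pi\varphi)\le C_1^n2^j .
\end{equation}
Choose $\eps_1$ so that $(C_1e^\gamma)^{\eps_1}\le2^{1/4}$.

\emph{The measures $\mu_\pi$ are spread out.}
Put $\delta=4^{-j}$ and $n'=Aj$. Here $A$ is a fixed integer so large that $e^{-n'}\le\delta$ and $p_*^{n'}\le\delta^d$. Consider the path of the chain that has length $n'$ and ends at $x_{-n}$.

Along a block with mark $e$, the ratio of $p_w$ to the Jacobian is at most $e^{-\gamma N}\Lambda^e$. A suffix $u$ of our path consists of some number $i$ of whole blocks and a part of one more. Hence, on the event~\eqref{e:deep},
\[
 p_u/J_u\le L^{dN}e^{-\gamma Ni}\Lambda^{2\eps(r+i)}\le L^{dN}e^{\gamma n/50}.
\]
Thus $\Psi_\delta\le L^{dN}e^{\gamma n/50}\delta^d$ for this path.

Apply Proposition~\ref{p:frost} to paths of length $n'$, with $\gamma\eps_1/(40A)$ in the role of $\eps$. Its loss factor is then at most $e^{\gamma n/20}$ for large $j$. Write $\mu_\pi=\mu_\pi'+\mu_\pi''$ according to whether our path is $\kappa$-regular or not.

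All the measures $\mu_\pi''$ are dominated by one measure of mass at most $e^{-cn'}$, namely the law of $x_{-n}$ restricted to the irregular paths. Since $\sum_\pi|T_\pi\varphi|\le P^n|\varphi|\le2$, they contribute at most $2e^{-cn'}$ to~\eqref{e:split}.

For the other measures, part (ii) of the proposition gives
\[
 \mu_\pi'(B(y,\delta))\le Ce^{\gamma n/20+\gamma n/50}\delta^d\qquad\text{for all }y .
\]
Comparing $|T_\pi\varphi|$ with its averages over $\delta$-balls, we get
\[
 \int|T_\pi\varphi|\,d\mu_\pi'\le Ce^{\gamma n/20+\gamma n/50}\|T_\pi\varphi\|_2+\delta\Lip(T_\pi\varphi).
\]

\emph{Conclusion.}
Insert~\eqref{e:small} and sum over $\pi$. Since $\frac1{100}+\frac1{20}+\frac1{50}+\frac1{50}-\frac15=-\frac1{10}$, we find
\[
 \Big|\int\varphi\,d\nu\Big|\le2e^{-cn'}+Ce^{-\gamma n/10}+C2^{-j/4}.
\]
Both $n$ and $n'$ are comparable to $j$, so \eqref{e:goal} holds. This completes the proof of Theorem~\ref{t:ac}.\qed

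\subsection{Minimal sets}

\begin{proof}[Proof of Corollary~\ref{c:min}]
Let $K$ be a minimal set, and put $m_i=\min_KJ_i$. Take $p_i=m_i/\sum_lm_l$. The set $K$ carries an ergodic stationary measure $\mu$, and
\[
 H+\chi(\mu)\ge\sum_ip_i\log(m_i/p_i)=\log\sum_im_i .
\]
If this is positive, then $\mu$ is absolutely continuous, so $\vol K>0$. For the second claim, minimality gives $K=\bigcup_if_i(K)$. Hence $\vol K\le\big(\sum_i\max_KJ_i\big)\vol K$.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Weak dissipation}
Suppose that $|\det Df_i|>1/s$ everywhere, and take $p_i=1/s$. Then $H+\chi>0$ for every stationary measure. By the ergodic decomposition, \emph{all} stationary measures of a typical system in this open set are absolutely continuous. The set includes all pairs of circle diffeomorphisms with derivatives greater than $1/2$. In any dimension, it includes a $C^1$-neighborhood of the volume-preserving tuples, whatever their Lyapunov exponents are.

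\subsection{One minimal system, both kinds of measures}
Let $f_1$ be an orientation-preserving circle diffeomorphism with $f_1'>1/2$ and exactly two fixed points, a hyperbolic attractor $z_+$ and a hyperbolic repeller $z_-$. Let $f_2$ be an irrational rotation with $f_2^{-1}(z_-)\ne z_+$. All $C^1$-close pairs are minimal \cite[Proposition~6.1]{KKO}. Take a typical pair among them, and keep the same notation. For $p=(1/2,1/2)$ its stationary measures are absolutely continuous, by the previous example.

Now let $p_2\to0$. Every limit of stationary measures $\mu$ is $f_1$-invariant, so it is carried by $\{z_+,z_-\}$. Choose a small open arc $U\ni z_-$ such that $f_1^{-1}U\subset U$ and the closure of $f_2^{-1}U$ avoids both fixed points. Stationarity gives $\mu(U)\le p_1\mu(U)+p_2\mu(f_2^{-1}U)$. Hence $\mu(U)\le\mu(f_2^{-1}U)\to0$, and $\mu$ tends to the Dirac mass at $z_+$. Therefore $\chi\to\log f_1'(z_+)<0$, while $H\to0$. For small $p_2$ the ergodic stationary measures are singular, and their dimension $H/|\chi|$ tends to zero. So both cases of Theorem~\ref{t:ac} occur for a single robustly minimal system.

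\subsection{Exceptional systems}
The word ``typical'' cannot be dropped. If the generators have a common fixed point at which all Jacobians exceed $1/s$, then the Dirac mass at this point is stationary, and $H+\chi>0$ for the uniform $p$.

\appendix
\section{Chains of quotients}\label{s:chains}

\begin{proof}[Proof of Lemma~\ref{l:chain}]
The maps $G_i\to G_{i+1}$ are surjective. They are locally injective because the patterns are folded, so they are injective on fundamental groups. In particular, $G_T$ has rank at least $2$ and at most $E$ edges.

Suppose that $G_T$ has rank at least $3$. Take a connected subgraph of rank $3$ without vertices of valence one. Its branch points cut it into at most six arcs. Delete the longest arc. Some component of the rest has rank at least $2$, and it has at most $5E/6$ edges. It contains the required pattern.

Suppose now that all the $G_i$ have rank $2$, and that $G_T$ contains no pattern of the required kind. We show that $2^T\le4E^2$. Remove from $G_T$ all the edges that have exactly one preimage in $G_0$, keeping the vertices. Call the result $Y_T$, and let $Y_i$ be its preimage in $G_i$. The graph $G_T$ has more than $5E/6$ edges, so $Y_T$ has fewer than $E/6$. Hence each component of $Y_T$ has rank at most $1$, and the same is then true for every $Y_i$.

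The Euler characteristic of $Y_i$ is therefore the number of its tree components. It does not depend on $i$, since all the $G_i$ have the same Euler characteristic and the same number of edges was removed from each. Over a tree component of $Y_{i+1}$ there lies at least one component of $Y_i$, and all such components are trees. Comparing the numbers, we see that there is exactly one, and that $Y_i$ has no other tree components. So over each component of rank $1$ there lie only components of rank $1$, at least one of them. The cycle of each covers the cycle below it.

Let $\Phi_i$ be the product of the doubled lengths of the cycles of $Y_i$. There are at most two cycles, so $1\le\Phi_i\le4E^2$. We have $\Phi_i\ge2\Phi_{i+1}$, unless $Y_i\to Y_{i+1}$ is bijective on components and an isomorphism on all their fundamental groups.

In that exceptional case the map would be injective on vertices. Indeed, let $v$ and $v'$ have the same image. They lie in one component, and a reduced path from $v$ to $v'$ maps to a reduced loop. This loop is also the image of a reduced loop at $v$, and local injectivity gives $v=v'$. But the quotient is proper and $Y_i$ contains all the vertices of $G_i$, so the exceptional case does not occur. Hence $2^T\le\Phi_0/\Phi_T\le4E^2$.
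\end{proof}

\begin{thebibliography}{BLOR}

\bibitem[BPS]{BPS} B.~B\'ar\'any, M.~Pollicott, K.~Simon, Stationary measures for projective transformations: the Blackwell and Furstenberg measures, \emph{J. Stat. Phys.} 148 (2012).

\bibitem[BZ]{BZ} T.~B\'enard, Z.~Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

\bibitem[Bo]{Bo} J.~Bourgain, Finitely supported measures on $SL_2(\bbR)$ which are absolutely continuous at infinity, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012.

\bibitem[BEFR]{BEFR} A.~Brown, A.~Eskin, S.~Filip, F.~Rodriguez Hertz, Absolute continuity of invariant measures for random diffeomorphisms, arXiv:2610.22654.

\bibitem[BLOR]{BLOR} A.~Brown, H.~Lee, D.~Obata, Y.~Ruan, Absolute continuity of stationary measures, preprint, 2024.

\bibitem[DD]{DD} J.~DeWitt, D.~Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

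\bibitem[HJX]{HJX} W.~He, Y.~Jiao, D.~Xu, Dimension theory of group actions by circle diffeomorphisms I: Stationary measures, arXiv:2610.13254.

\bibitem[Ho]{Ho} M.~Hochman, On self-similar sets with overlaps and inverse theorems for entropy, \emph{Ann. of Math.} 180 (2014).

\bibitem[HS]{HS} M.~Hochman, B.~Solomyak, On the dimension of Furstenberg measure for $SL_2(\bbR)$ random matrix products, \emph{Invent. Math.} 210 (2017).

\bibitem[HSY]{HSY} B.~Hunt, T.~Sauer, J.~Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem[JPS]{JPS} T.~Jordan, M.~Pollicott, K.~Simon, Hausdorff dimension for randomly perturbed self affine attractors, \emph{Comm. Math. Phys.} 270 (2007).

\bibitem[KH]{KH} V.~Kaloshin, B.~Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007).

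\bibitem[Kif]{Kif} Yu.~Kifer, \emph{Ergodic Theory of Random Transformations}, Birkh\"auser, 1986.

\bibitem[Kit]{Kit} S.~Kittle, Absolutely continuous Furstenberg measures, preprint, 2023.

\bibitem[KKO]{KKO} V.~Kleptsyn, Yu.~Kudryashov, A.~Okunev, Classification of generic semigroup actions of circle diffeomorphisms, arXiv:1804.00951.

\bibitem[LR]{LR} Z.~Landau, A.~Russell, Random Cayley graphs are expanders: a simple proof of the Alon--Roichman theorem, \emph{Electron. J. Combin.} 11 (2004).

\bibitem[LY]{LY} F.~Ledrappier, L.-S.~Young, Dimension formula for random transformations, \emph{Comm. Math. Phys.} 117 (1988).

\bibitem[Ma]{Ma} D.~Malicet, Random walks on $\mathrm{Homeo}(S^1)$, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[PS]{PS} M.~Pollicott, K.~Simon, The Hausdorff dimension of $\lambda$-expansions with deleted digits, \emph{Trans. Amer. Math. Soc.} 347 (1995).

\bibitem[Sh]{Sh} P.~Shmerkin, On the exceptional set for absolute continuity of Bernoulli convolutions, \emph{Geom. Funct. Anal.} 24 (2014).

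\bibitem[SSU]{SSU} K.~Simon, B.~Solomyak, M.~Urba\'nski, Invariant measures for parabolic IFS with overlaps and random continued fractions, \emph{Trans. Amer. Math. Soc.} 353 (2001).

\bibitem[So]{So} B.~Solomyak, On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem), \emph{Ann. of Math.} 142 (1995).

\bibitem[St]{St} J.~Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983).

\bibitem[Tr]{Tr} J.~Tropp, An introduction to matrix concentration inequalities, \emph{Found. Trends Mach. Learn.} 8 (2015).

\bibitem[Ts1]{Ts1} M.~Tsujii, Fat solenoidal attractors, \emph{Nonlinearity} 14 (2001).

\bibitem[Ts2]{Ts2} M.~Tsujii, Physical measures for partially hyperbolic surface endomorphisms, \emph{Acta Math.} 194 (2005).

\end{thebibliography}

\end{document}
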